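\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Poly}{\operatorname{Poly}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\thb}{\bar\vartheta}

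\title{Lower Bounds for Monotone Polynomial Programs\\ Through Ideal Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove exponential lower bounds for monotone circuits that can do linear algebra, with different parts of a circuit working over different fields. The model contains monotone Boolean circuits, monotone span programs, and the monotone polynomial programs of Pudl\'ak and Sgall [DIMACS 1998], for which no superpolynomial lower bound appears to have been known. The proof lifts linear degree lower bounds for polynomial calculus to circuit size, and it treats all fields at once by means of the integral pseudo-reduction operators of Conneryd, Ghannane, and Pang [SODA 2026]. As applications, we obtain exponential lower bounds for approximate graph coloring, for clique, and for a monotone function in~$\mathsf{P}$.
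\end{abstract}

\section{Introduction}

Monotone computation is one of the few settings in which exponential lower bounds can be proved for explicit functions. Two of its models have received particular attention. A \emph{monotone circuit} is built from AND and OR gates, and draws its strength from using an intermediate result many times. A \emph{monotone span program}~\cite{KW93} lets every true input variable contribute some vectors, and accepts if they span a given target. It performs a single step, but that step is Gaussian elimination.

Neither model simulates the other. Deciding whether a system of parity equations is unsolvable is easy for span programs over $\F_2$ and exponentially hard for monotone circuits~\cite{GKRS19}. Conversely, there are functions with small monotone circuits that need exponentially large span programs over every field~\cite{RPRC16,PR18}. Consequently, any method that proves lower bounds for one of the models must either fail for the other or overlook these examples.

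Many natural algorithms use both resources. They solve a linear system, draw conclusions from the result, add the conclusions to the system, and repeat. Degree-bounded Gr\"obner basis computation is of this kind. This paper proves lower bounds for monotone computation in which linear algebra and reuse may be combined freely.

\subsection{Monotone Computation with Linear Algebra}

The classical model of this type is due to Pudl\'ak and Sgall~\cite{PS98}. A \emph{monotone polynomial program} is a list of polynomials in auxiliary variables, each labeled by an input variable. It accepts if the polynomials with true labels have a polynomial calculus refutation within a prescribed degree. Pudl\'ak and Sgall introduced these programs as interpolants for polynomial calculus, in the same way that span programs are interpolants for Nullstellensatz. Polynomial programs of degree one are span programs, and those of constant degree simulate monotone circuits.

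We work in a more general model, which we call \emph{subspace circuits}. Every wire carries a subspace of some space $\F^s$, and the gates take sums, intersections, and images and preimages under fixed linear maps. A wire with $s=1$ carries a bit, and a bit may be handed over to a part of the circuit that works over another field. The size of a circuit is the sum of the dimensions $s$ of its gates. The fields and the linear maps are arbitrary and free of charge. Subspace circuits efficiently simulate circuits whose gates are span programs or polynomial programs, each gate over a field of its own (Proposition~\ref{prop:simulation}).

\subsection{Lower Bounds for Monotone Models}

Razborov~\cite{Raz85} proved the first superpolynomial lower bounds for monotone circuits. Exponential bounds followed in~\cite{And85,AB87}, and Tardos~\cite{Tar88} observed that they apply to a function in $\mathsf P$. For span programs, Babai, G\'al, and Wigderson~\cite{BGW99} obtained superpolynomial bounds, and G\'al~\cite{Gal01} showed that the rank measure of Razborov~\cite{Raz90} applies to them. Exponential bounds were proved by Robere, Pitassi, Rossman, and Cook~\cite{RPRC16} over the reals, and by Pitassi and Robere~\cite{PR18} over every field.

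These arguments do not extend to the combined models. The circuit lower bounds proceed one gate at a time and rely on the gates having small fan-in. The rank measure accommodates a span program, but it may double at every gate of a circuit. To the best of our knowledge, no superpolynomial lower bound has been proved for monotone polynomial programs since their introduction, over any field. We are not aware of one even for the weaker model of circuits whose gates are span programs over $\F_2$.

\subsection{Monotone Complexity and Proof Complexity}

Many of the strongest monotone lower bounds come from \emph{lifting theorems}, which originate in the work of Raz and McKenzie~\cite{RM99} and turn a hard formula into a hard function. Garg, G\"o\"os, Kamath, and Sokolov~\cite{GGKS20} lifted resolution width to monotone circuit size, and Pitassi and Robere~\cite{PR18} lifted Nullstellensatz degree to span program size; see also~\cite{LMMPZ22,dRMNPRV20}. These two theorems are the results closest to ours. Polynomial calculus~\cite{CEI96} simulates both proof systems, and we know of no previous lifting theorem from its degree to a model that contains both circuits and span programs. Polynomial calculus degree has recently been used to prove size lower bounds for resolution over parities and over polynomials~\cite{Bra26,Pan26}, but those results concern proofs and not monotone computation.

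Our starting point is the work of Conneryd, Ghannane, and Pang~\cite{CGP26} on algorithms for constraint satisfaction that alternate local consistency with linear equations. They show that the local pseudo-reduction operators of Alekhnovich and Razborov~\cite{Raz98,AR03} have integer coefficients when the monomial order is lexicographic. Evaluating such an operator at a local solution then produces an integer solution of the linear system, with any chosen surviving partial assignment receiving the value~$1$. They use this to fool one particular algorithm, cohomological $k$-consistency. We show that the same operators fool every small monotone circuit that alternates between propagation and linear algebra over fields.

\subsection{Our Contributions}

Our main result is an exponential lower bound for subspace circuits. The input variables are the potential edges of a graph.

\begin{theorem}[Informal]\label{thm:intro-main}
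For every constant $\ell\ge3$ there is $\delta>0$ such that subspace circuits need size $2^{M^\delta}$ to distinguish $3$-colorable graphs on $M$ vertices from graphs that are not $\ell$-colorable. A bound of the same form holds for the clique function and for an explicit monotone function in $\mathsf P$. In particular, these functions require monotone polynomial programs of exponential size over every field.
\end{theorem}

The formal statements are Theorem~\ref{thm:coloring} and Corollary~\ref{cor:explicit}. They follow from a lifting theorem (Theorem~\ref{thm:lifting}), which for circuits over a single field requires nothing but a degree lower bound.

\begin{theorem}[Informal]\label{thm:intro-lifting}
Suppose that a system of constant-arity constraints on $N$ Boolean variables requires polynomial calculus degree $\Omega(N)$ over $\F$. Then its composition with an index gadget of suitable size $m=N^{O(1)}$ defines a monotone function that requires subspace circuits of size $m^{\Omega(N)}$ over $\F$.
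\end{theorem}

This is optimal up to the constant in the exponent. It implies that a function with small span programs over $\F_2$ is exponentially hard for subspace circuits over any field of characteristic other than two (Corollary~\ref{cor:xor}). Separations of this kind were known for monotone circuits~\cite{GKRS19} and for span programs~\cite{PR18}.

We point out two limitations. Our gadget has polynomial size only when the degree lower bound is linear, so we do not obtain a lifting theorem for all degrees. Also, the constant $\delta$ in Theorem~\ref{thm:intro-main} is small, and we have not tried to optimize it.

\subsection{Technical Overview}

The accepted inputs that we consider are indexed by \emph{rows} $x\in[m]^N$ and the rejected ones by \emph{columns} $y\in\{0,1\}^{N\times m}$. A row and a column together determine the assignment $y_x=(y_{1,x_1},\dots,y_{N,x_N})$ to the variables of a hard formula.

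\paragraph{The Rank Method:}
Let $K$ be a space of low-degree polynomials that contains the axioms, is closed under low-degree derivations, and does not contain~$1$. Following~\cite{RPRC16,PR18}, we consider the matrices with entries $p(y_x)$, where $p$ is orthogonal to $K$. Some such matrix has rank close to $m^N$. On a rectangle where an axiom is violated, however, $p$ agrees with a polynomial of much smaller degree, and the rank falls far below $m^N$. We attach to every gate a number, its \emph{defect}, which extends this rank to gates that compute subspaces. The defect is small at the inputs, large at the output, and subadditive.

\paragraph{Reusing a Gate:}
Subadditivity by itself gives lower bounds only for formulas. The main new step is a \emph{compression lemma}: if the defect of a gate has grown from $\tau$ to $2\tau$, then deleting a tiny fraction of the rows and columns brings it back to $\tau$. As in~\cite{GGKS20}, the deletions can be afforded once per gate.

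Compression is where polynomial calculus enters. Since $K$ is closed under multiplication by variables, multiplying row $x$ of our matrices by the bit $y_{i,x_i}$ hardly increases their joint rank. We show that this forces the rows with different values of $x_i$ to be nearly independent. When this holds for every $i$, most of the rank must come from a small set of rows, which we delete.

\paragraph{Changing the Field:}
Rank depends on the field, so a bit with small defect over $\F_2$ could have large defect over $\F_3$. To pass between fields we show that small defect of a bit is, up to a few deletions, equivalent to a combinatorial property: each row has a few coordinates on which $y_x$ is always an excluded partial assignment. For this to be useful, all fields must agree on which partial assignments are excluded. Separate degree lower bounds over each field do not provide such an agreement, but the operators of~\cite{CGP26} do. The reduction of the indicator of a partial assignment is either zero or an integer polynomial that takes the value $1$ somewhere, and in the second case it is nonzero in every characteristic.

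\paragraph{Applications:}
For Theorem~\ref{thm:intro-main} we lift the operator for $3$-coloring a random regular graph, which~\cite{CGP26} derive from~\cite{CdRNPR23}. The Lov\'asz theta function certifies that this graph is not $3$-colorable, and this gives the hard function in $\mathsf P$.

\subsection{Paper Organization}

Section~\ref{sec:prelims} contains the preliminaries. We define the defect in Section~\ref{sec:defect} and prove the lifting theorem in Section~\ref{sec:lifting}, assuming the compression lemma, whose proof occupies Section~\ref{sec:compression}. Sections~\ref{sec:coloring} and~\ref{sec:single} contain the applications, and Section~\ref{sec:conclusion} lists some open problems.

\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$, and $\log$ is the base-$2$ logarithm. All vector spaces to which we assign a dimension are finite-dimensional.

\subsection{Polynomials on the Boolean Cube}

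Functions $\{0,1\}^N\to\F$ are identified with multilinear polynomials in $z_1,\dots,z_N$, and $\Poly_j$ is the space of those of degree at most $j$. A \emph{partial assignment} is an element $\sigma\in\{0,1\}^I$ with $I\subseteq[N]$, and its \emph{size} is $|I|$. The function $\one_\sigma\in\Poly_{|I|}$ is the indicator of the points that extend $\sigma$.

Orthogonal complements are taken with respect to the nondegenerate bilinear form
\[
\langle p,f\rangle=\sum_{z\in\{0,1\}^N}(-1)^{z_1+\dots+z_N}\,p(z)f(z).
\]

\begin{fact}\label{fact:duality}
Over every field, the following hold.
\begin{enumerate}
\item $\langle hp,f\rangle=\langle p,hf\rangle$ for all functions $h,p,f$.
\item $\Poly_j^{\perp}=\Poly_{N-j-1}$ for $0\le j<N$.
\item For $\sigma\in\{0,1\}^I$, the value $\langle p,\one_\sigma\rangle$ is, up to sign, the coefficient of $\prod_{i\notin I}z_i$ in the polynomial $p|_\sigma$ obtained by substituting $\sigma$ into $p$.
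\end{enumerate}
\end{fact}

\begin{proof}
The first item is immediate. The alternating sum of a multilinear monomial over a cube is zero unless the monomial contains every variable of the cube, in which case it is $\pm1$. This gives the third item and the inclusion $\Poly_{N-j-1}\subseteq\Poly_j^\perp$. The two spaces have the same dimension.
\end{proof}

Fix a monomial order and a set $B\subseteq\{0,1\}^k$. A monomial is \emph{standard} for $B$ if it is not the leading monomial of a polynomial that vanishes on $B$. Standard monomials are multilinear, every divisor of a standard monomial is standard, and the standard monomials form a basis of the functions on $B$ (see, e.g.,~\cite{CLO15}). In particular, there are exactly $|B|$ of them. The \emph{reduction} of a polynomial modulo the vanishing ideal of $B$ is the unique combination of standard monomials that agrees with it on $B$.

\subsection{Polynomial Calculus}

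Polynomial calculus~\cite{CEI96} derives polynomials from given axioms and the Boolean axioms $z_i^2-z_i$ by taking linear combinations and multiplying by variables. A \emph{refutation} is a derivation of $1$, and its degree is the largest degree of a polynomial in it. We use the following description of degree lower bounds.

\begin{definition}[Pseudo-ideal]
A \emph{degree-$D$ pseudo-ideal} over $\F$ is a subspace $K\subseteq\Poly_D$ such that $z_if\in K$ for all $i\in[N]$ and all $f\in K\cap\Poly_{D-1}$.
\end{definition}

Every member of the smallest degree-$D$ pseudo-ideal containing a set of axioms has a derivation of degree at most $D$. If there is no refutation of degree $D$, this pseudo-ideal therefore does not contain~$1$.

\subsection{Subspace Circuits}

\begin{definition}[Subspace circuit]
A \emph{subspace circuit} on inputs $\xi\in\{0,1\}^k$ is a sequence of gates. Every gate $g$ has a field $\F_g$ and a dimension $s_g\ge1$, and computes a subspace $g(\xi)\subseteq\F_g^{s_g}$. A gate of dimension one is a \emph{bit}, and its two possible values $\{0\}$ and $\F_g$ are identified with $0$ and $1$. Each gate is of one of the following types.
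\begin{description}
\item[Input:] a bit equal to some $\xi_j$.
\item[Constant:] a fixed subspace.
\item[Sum or intersection:] $g_1(\xi)+g_2(\xi)$ or $g_1(\xi)\cap g_2(\xi)$, for earlier gates with the same field and dimension as $g$.
\item[Image or preimage:] $\phi(g_1(\xi))$ or $\phi^{-1}(g_1(\xi))$, for an earlier gate with the same field as $g$ and a fixed linear map $\phi$.
\item[Transfer:] a bit equal to an earlier bit, which may have a different field.
\end{description}
The last gate is a bit and is the output. The \emph{size} of the circuit is $\sum_g s_g$.
\end{definition}

All gates are monotone with respect to inclusion, so the circuit computes a monotone function.

A \emph{monotone polynomial program} over $\F$ consists of auxiliary variables, a finite set $\mathcal M\ni1$ of monomials in them, and a list of polynomials in $\spn\mathcal M$, each labeled by an input variable or by the constant $1$. It accepts if $1$ can be derived from the polynomials with true labels, by linear combinations and multiplications by variables, without leaving $\spn\mathcal M$. Its size is the total number of auxiliary variables, monomials and listed polynomials. The programs of Pudl\'ak and Sgall are the case where $\mathcal M$ consists of all monomials up to some degree.

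\begin{proposition}\label{prop:simulation}
\leavevmode
\begin{enumerate}
\item Consider a circuit whose gates are ANDs, ORs, monotone span programs and monotone polynomial programs over arbitrary fields, of total size $S$. It is simulated by a subspace circuit of size $O(S^3)$ over the same fields.
\item If $f$ has a subspace circuit of size $S$, then so does its dual $\xi\mapsto\neg f(\neg\xi)$.
\end{enumerate}
\end{proposition}

The routine proof is in Appendix~\ref{app:simulation}.

\subsection{The Index Gadget}\label{sec:gadget}

Throughout Sections~\ref{sec:defect}--\ref{sec:compression} we fix integers $N$, $w\ge1$ and $m\ge2$ with
\begin{equation}\label{eq:params}
4w\le N\qquad\text{and}\qquad m^{w}\ge(100N^2\log m)^N,
\end{equation}
and we put
\[
\tau=m^{N-2w},\qquad\theta=m^{-3N}.
\]
Note that \eqref{eq:params} implies $2^N\le m^w$, $\;3\tau\le m^N$ and $m\ge(100N^2\log m)^4$. If $w=\Omega(N)$, then the second condition in \eqref{eq:params} holds for large $N$ with $m=N^{\lceil3N/w\rceil}=N^{O(1)}$.

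A \emph{row} is an element $x\in[m]^N$ and a \emph{column} is an element $y\in\{0,1\}^{N\times m}$. The \emph{density} of a set of columns is its size divided by $2^{Nm}$. A \emph{partial row} is an element $a\in[m]^I$ with $I\subseteq[N]$, and we write $|a|=|I|$. It defines a partial assignment and a monomial,
\[
y_a=(y_{i,a_i})_{i\in I}\in\{0,1\}^I\qquad\text{and}\qquad y^a=\prod_{i\in I}y_{i,a_i}.
\]
We write $x_I$ for the restriction of $x$ to $I$. There are at most $2^Nm^j$ partial rows with $|a|\le j$. If $q\in\Poly_j$, then for every row $x$ the function $y\mapsto q(y_x)$ is a linear combination of monomials $y^a$ with $|a|\le j$.

Given a set $Y$ of columns and a vector space $Q_y$ for every $y\in Y$, a \emph{section} is an element $f=(f(y))_{y\in Y}$ of $\bigoplus_{y\in Y}Q_y$. Its \emph{support} is the set of $y$ with $f(y)\ne0$. Sections are multiplied by scalar functions of $y$ pointwise.

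\section{Subspace Circuits and Pseudo-Ideals}\label{sec:defect}

In this section we use a pseudo-ideal to define a progress measure on gates, and we establish the two properties of the measure that hold for all gates. We first name the object that will be lifted.

\begin{definition}[Realizable family]\label{def:realizable}
Let $\kappa$ be a set of partial assignments of size at most $w$ that contains the empty assignment. We say that $\kappa$ is \emph{realizable over $\F$} if there is a degree-$4w$ pseudo-ideal $K_\F$ over $\F$ such that, for all partial assignments $\sigma$ of size at most $w$,
\[
\one_\sigma\in K_\F\iff\sigma\notin\kappa .
\]
\end{definition}

Fix a family $\kappa$ and a subspace circuit such that $\kappa$ is realizable over each field of the circuit. For each of these fields fix $K_\F$ and let $\mathcal P_\F=K_\F^\perp$. Fix also maps $\alpha$ and $\beta$ that send rows and columns, respectively, to inputs of the circuit.

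\begin{definition}[Defect]
Let $g$ be a gate with field $\F$ and dimension $s$, and let $X$ and $Y$ be sets of rows and columns. For $y\in Y$ let $Q_y=\F^s/g(\beta(y))$, and write $[v]_y$ for the class of $v\in\F^s$ in $Q_y$. For $x\in X$ define the space of sections
\[
L_x(g)=\spn\bigl\{\,y\mapsto p(y_x)\,[v]_y \;:\; p\in\mathcal P_\F,\ v\in g(\alpha(x))\,\bigr\},
\]
and let $L(g)=\sum_{x\in X}L_x(g)$. The \emph{defect} of $g$ on $X\times Y$ is $\df(g)=\dim L(g)$.
\end{definition}

Shrinking $X$ or $Y$ cannot increase the defect.

\begin{lemma}[Subadditivity]\label{lem:subadditive}
On any $X\times Y$, a constant gate has defect $0$, an image or preimage $g$ of $g_1$ satisfies $\df(g)\le\df(g_1)$, and a sum or intersection $g$ of $g_1$ and $g_2$ satisfies $\df(g)\le\df(g_1)+\df(g_2)$.
\end{lemma}

\begin{proof}
For a constant gate, $v\in g(\alpha(x))=g(\beta(y))$ implies $[v]_y=0$. For the other cases, let $Q_y^1$ and $Q_y^2$ be the quotients that belong to $g_1$ and $g_2$. Linear maps between the quotients, one for each $y$, induce a linear map between sections.

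If $g=\phi(g_1)$, then $\phi$ induces maps $Q^1_y\to Q_y$. Every $v\in g(\alpha(x))$ is the image of a vector in $g_1(\alpha(x))$, so $L(g)$ is the image of $L(g_1)$. If $g=g_1+g_2$, then we have maps $Q_y^1\oplus Q_y^2\to Q_y$ given by addition. Every $v\in g(\alpha(x))$ is a sum of vectors in $g_1(\alpha(x))$ and $g_2(\alpha(x))$, so $L(g)$ is the image of $L(g_1)\oplus L(g_2)$.

If $g=\phi^{-1}(g_1)$, then $\phi$ induces injections $Q_y\to Q^1_y$, which embed $L(g)$ in $L(g_1)$. If $g=g_1\cap g_2$, then the diagonal maps $Q_y\to Q_y^1\oplus Q_y^2$ are injective and embed $L(g)$ in $L(g_1)\oplus L(g_2)$.
\end{proof}

The next lemma says that the spaces $L_x(g)$ are almost closed under multiplication by the bits that $x$ points to.

\begin{lemma}[Near-invariance]\label{lem:invariance}
Let $g$ be a gate of dimension $s\le m^w$. On any $X\times Y$ there is a space $H\supseteq L(g)$ of sections with $\dim H\le\df(g)+\tau$ such that $y_{i,x_i}\cdot L_x(g)\subseteq H$ for all $x\in X$ and $i\in[N]$.
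\end{lemma}

\begin{proof}
Let $p\in\mathcal P_\F$. For every $f\in K_\F\cap\Poly_{4w-1}$ we have $z_if\in K_\F$, and hence $\langle z_ip,f\rangle=\langle p,z_if\rangle=0$. By Fact~\ref{fact:duality},
\[
z_ip\in(K_\F\cap\Poly_{4w-1})^\perp=\mathcal P_\F+\Poly_{N-4w}.
\]
Write $z_ip=p'+q$ accordingly. For $v\in g(\alpha(x))$ we get
\[
y_{i,x_i}\,p(y_x)[v]_y=p'(y_x)[v]_y+q(y_x)[v]_y .
\]
The first term on the right is in $L_x(g)$. The second is in the span $H_0$ of the sections $y\mapsto y^a[u]_y$ with $|a|\le N-4w$ and $u\in\F^s$. Since $\dim H_0\le s\,2^Nm^{N-4w}\le\tau$, we may take $H=L(g)+H_0$.
\end{proof}

\section{From Pseudo-Ideals to Circuit Lower Bounds}\label{sec:lifting}

This section proves the lifting theorem, apart from the compression lemma. We begin with the field-independent notion that governs input and transfer gates.

\begin{definition}[Certified rectangle]
Let $A$ be a set of rows and $B$ a set of columns. A \emph{certificate} for a row $x$ against $B$ is a set $I\subseteq[N]$ with $|I|\le w$ such that $y_{x_I}\notin\kappa$ for all $y\in B$. The rectangle $A\times B$ is \emph{certified} if every $x\in A$ has a certificate against $B$.
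\end{definition}

\begin{theorem}[Lifting theorem]\label{thm:lifting}
Assume \eqref{eq:params}, and let $\kappa$ be realizable over every field in a class $\mathfrak F$. Let $\alpha\colon[m]^N\to\{0,1\}^k$ and $\beta\colon\{0,1\}^{N\times m}\to\{0,1\}^k$ be such that the rectangle
\[
\{x:\alpha(x)_j=1\}\times\{y:\beta(y)_j=0\}
\]
is certified for each $j\in[k]$. Then every subspace circuit with fields in $\mathfrak F$ that accepts all $\alpha(x)$ and rejects all $\beta(y)$ has size greater than $\frac12m^{w/2}$.
\end{theorem}

For a rectangle $A\times B$, let $\rk_\F(A\times B)$ be the dimension of the span of the functions $y\mapsto p(y_x)$ on $B$, where $x\in A$ and $p\in\mathcal P_\F$. The \emph{rectangle of a bit} $g$ in $X\times Y$ is
\[
\{x\in X:g(\alpha(x))=1\}\times\{y\in Y:g(\beta(y))=0\}.
\]
By definition, the defect of a bit $g$ is the value of $\rk_{\F_g}$ on its rectangle. The next three lemmas relate this quantity to certificates. In each of them, $\F$ is any field over which $\kappa$ is realizable. The first is the degree drop behind the rank method of~\cite{RPRC16,PR18,dRMNPRV20}.

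\begin{lemma}\label{lem:certified-small}
If $A\times B$ is certified, then $\rk_\F(A\times B)\le\tau$.
\end{lemma}

\begin{proof}
Let $p\in\mathcal P_\F$, and let $\sigma\notin\kappa$ have size at most $w$. Then $\one_\sigma\in K_\F$, and multiplying by one variable at a time shows that $\one_\sigma f\in K_\F$ for all $f\in\Poly_{3w}$. Hence $\one_\sigma p$ is orthogonal to $\Poly_{3w}$ and has degree less than $N-3w$.

If $I$ is a certificate for $x$, then for all $y\in B$ we have
\[
p(y_x)=\sum_{\sigma\in\{0,1\}^I\setminus\kappa}(\one_\sigma p)(y_x).
\]
All the functions in question are therefore spanned on $B$ by the monomials $y^a$ with $|a|\le N-3w$. There are at most $2^Nm^{N-3w}\le\tau$ of these.
\end{proof}

For the converse we use dense sets of pointers, as in~\cite{GLMWZ16,GGKS20,LMMPZ22}. Let $a\in[m]^I$. A nonempty set $A$ of rows is \emph{spread above $a$} if all its rows extend $a$ and, for each partial row $e$ with domain disjoint from $I$, at most an $m^{-|e|/2}$ fraction of $A$ extends $e$.

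\begin{lemma}\label{lem:spread-large}
Let $a\in[m]^I$ and $\sigma\in\kappa\cap\{0,1\}^I$. Suppose that $A$ is spread above $a$, that $B$ has density at least $\theta$, and that $y_a=\sigma$ for all $y\in B$. Then $\rk_\F(A\times B)\ge|A|/2$.
\end{lemma}

\begin{proof}
Let $J=[N]\setminus I$, and let $A_0$ be the set of $x\in A$ for which the monomial $y^{x_J}$ is not standard for $B$. We first show that $|A_0|<|A|/2$. Suppose otherwise, and put $t=\lfloor3N\log m\rfloor+1\le4N\log m$, so that $2^{-t}<\theta$.

Choose a set $Z$ of variables $y_{i,j}$ by including each independently with probability $q=1/(2t)$. Let $T$ be $q^{-|J|}$ times the fraction of $x\in A_0$ such that $Z$ contains all variables of $y^{x_J}$. Then $\E[T]=1$. Two independent uniform members $x,x'$ of $A_0$ agree on a nonempty set $S\subseteq J$ with probability at most $2m^{-|S|/2}\le(2/\sqrt m)^{|S|}$. Therefore
\[
\E[T^2]=\E_{x,x'}\Bigl[q^{-|\{i\in J\,:\,x_i=x'_i\}|}\Bigr]
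\le\sum_{S\subseteq J}\Bigl(\frac{2}{q\sqrt m}\Bigr)^{|S|}
\le\exp\Bigl(\frac{4tN}{\sqrt m}\Bigr)\le2,
\]
where the last step uses \eqref{eq:params}. By the Cauchy--Schwarz inequality, $\Pr[T>0]\ge1/2$.

The union of $t$ independent copies of $Z$ contains each variable independently with probability at most $1/2$. Consequently, a uniformly random multilinear monomial is divisible by $y^{x_J}$ for some $x\in A_0$ with probability at least $1-2^{-t}$. Such monomials are not standard. Hence $B$ has at most $2^{-t}2^{Nm}<|B|$ standard monomials, a contradiction.

Since $\sigma\in\kappa$, we have $\one_\sigma\notin K_\F$, so there is $p\in\mathcal P_\F$ with $\langle p,\one_\sigma\rangle\ne0$. By Fact~\ref{fact:duality}, on $B$ the function $p(y_x)=p|_\sigma(y_{x_J})$ is a nonzero multiple of $y^{x_J}$ plus a combination of proper divisors of $y^{x_J}$. For $x\in A\setminus A_0$ all these monomials are standard, and the monomials $y^{x_J}$ are distinct and have the same degree. The corresponding functions are thus linearly independent.
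\end{proof}

\begin{lemma}\label{lem:small-certified}
If $\rk_\F(A\times B)\le\tau$, then deleting at most $m^{N-w/2}$ rows and a set of columns of density at most $m^{-N}$ from $A\times B$ leaves a certified rectangle.
\end{lemma}

\begin{proof}
As long as there are a partial row $a$ and a partial assignment $\sigma$ such that $\{y\in B:y_a=\sigma\}$ is nonempty and has density less than $\theta$, delete this set from $B$. Each of the at most $(2m+1)^N\le m^{2N}$ pairs $(a,\sigma)$ is used at most once, so the deleted columns have density at most $m^{-N}$. Call the remaining set $B'$.

Let $A_0$ be the set of rows in $A$ that have no certificate against $B'$. It suffices to show that $|A_0|\le m^{N-w/2}$, so suppose otherwise. Write $A_0(a)$ for the set of rows in $A_0$ that extend $a$, and choose a partial row $a\in[m]^I$ that maximizes $m^{|a|/2}|A_0(a)|$. By maximality, $A_0(a)$ is spread above $a$. Comparing $a$ with the empty partial row gives
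\[
m^{N-|a|/2}\ge m^{|a|/2}|A_0(a)|\ge|A_0|>m^{N-w/2},
\]
so $|a|<w$ and $|A_0(a)|>m^{N-w}$.

The set $I$ is not a certificate for the rows in $A_0(a)$. Hence some $y\in B'$ has $\sigma:=y_a\in\kappa$, and then $\{y\in B':y_a=\sigma\}$ has density at least $\theta$. Lemma~\ref{lem:spread-large} yields $\rk_\F(A\times B)>m^{N-w}/2>\tau$, a contradiction.
\end{proof}

The last ingredient is a statement of linear algebra that does not refer to circuits or to $\kappa$. It is proved in Section~\ref{sec:compression}.

\begin{lemma}[Compression lemma]\label{lem:compression}
Let $X$ be a set of rows, and let $H$ be a space of sections over a set $Y$ of columns with $\dim H\le3\tau$. For $x\in X$ let $L_x\subseteq H$ be a subspace such that $y_{i,x_i}\cdot L_x\subseteq H$ for all $i\in[N]$. Then there are $X'\subseteq X$ and $Y'\subseteq Y$ such that $|X\setminus X'|\le m^{N-w}$, the set $Y\setminus Y'$ has density at most $m^{-N}$, and the restriction of $\sum_{x\in X'}L_x$ to $Y'$ has dimension at most $\tau$.
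\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
Suppose that there is such a circuit of size at most $\frac12m^{w/2}$. Start with the set $X$ of all rows and the set $Y$ of all columns, and process the gates in order. We maintain that every processed gate has defect at most $\tau$ on the current $X\times Y$. Deletions preserve this property, so it suffices to consider the next gate $g$.

If $g$ is an input, then its rectangle is certified by assumption, and Lemma~\ref{lem:certified-small} applies. If $g$ is a constant, an image or a preimage, then Lemma~\ref{lem:subadditive} applies.

If $g$ is a sum or an intersection, then $\df(g)\le2\tau$ by Lemma~\ref{lem:subadditive}. Lemma~\ref{lem:invariance} provides a space $H$ as required by Lemma~\ref{lem:compression}. We replace $X$ and $Y$ by $X'$ and $Y'$, after which $\df(g)\le\tau$.

If $g$ is a transfer of the bit $g_1$, then $g$ and $g_1$ have the same rectangle. Apply Lemma~\ref{lem:small-certified} to it over the field of $g_1$, and delete the resulting rows and columns from $X$ and $Y$. The rectangle is now certified, so Lemma~\ref{lem:certified-small} over the field of $g$ gives $\df(g)\le\tau$.

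Each gate causes the deletion of at most $m^{N-w/2}$ rows and of columns of density at most $m^{-N}$. At the end, $X$ therefore contains at least half of all rows and $Y$ has density at least $1/2$. In particular, $X$ is spread above the empty partial row, since $2m^{-j}\le m^{-j/2}$ for $j\ge1$. The rectangle of the output bit is all of $X\times Y$, and the empty assignment is in $\kappa$. By Lemma~\ref{lem:spread-large}, the output has defect at least $m^N/4>\tau$, a contradiction.
\end{proof}

\section{Compressing the Defect}\label{sec:compression}

The compression lemma follows from one statement about columns and one about rows. For a space $H$ of sections, indices $i\in[N]$ and $j\in[m]$, and $c\in\{0,1\}$, let
\[
H^{i,j,c}=\{f\in H: f(y)=0\text{ whenever }y_{i,j}\ne c\}.
\]
The first statement is that if no member of $H$ has tiny support, then these subspaces cannot overlap much as $j$ varies. Its proof passes to a subspace of maximal slope, a device familiar from Harder--Narasimhan filtrations.

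\begin{lemma}[Column lemma]\label{lem:columns}
Let $H\neq0$ be a space of sections in which every nonzero member has support of density at least $\theta$. Then for all $i$ and $c$,
\[
\sum_{j\in[m]}\dim H^{i,j,c}\le\dim H\cdot\log\frac{\dim H}{\theta}.
\]
\end{lemma}

\begin{proof}
Write $H^j=H^{i,j,c}$. Among the nonzero subspaces $V\subseteq H$, choose one that maximizes
\[
\mu=\frac{\sum_j\dim(V\cap H^j)}{\dim V},
\]
and let $V^j=V\cap H^j$. Note that $\mu\le m$. As $H$ itself is a candidate, it suffices to bound $\mu$. By maximality, every subspace $W\subseteq V$ satisfies
\[
\sum_j\bigl(\dim(V^j+W)-\dim W\bigr)=\sum_j\bigl(\dim V^j-\dim(W\cap H^j)\bigr)\ge\mu\,(\dim V-\dim W).
\]
So if we add $V^j$ to $W$ for a uniformly random $j\in[m]$, the expected codimension of the result in $V$ is at most $1-\mu/m$ times that of $W$.

Draw $T$ from the Poisson distribution with mean $m\ln2$, then draw $T$ independent uniform indices from $[m]$, and let $J$ be the set of indices drawn. The set $J$ contains every index independently with probability $1/2$. By the previous paragraph, the expected codimension of $\sum_{j\in J}V^j$ in $V$ is at most
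\[
\dim V\cdot\E\bigl[(1-\mu/m)^T\bigr]=2^{-\mu}\dim V .
\]
Hence $\sum_{j\in J}V^j=V$ except with probability at most $2^{-\mu}\dim V$.

For a uniformly random $y\in\{0,1\}^{N\times m}$, the set $J(y)=\{j:y_{i,j}\ne c\}$ has the same distribution as $J$. If $j\in J(y)$, then $y$ is outside the support of every member of $V^j$. Thus the support of any $f\in V$ has density at most $2^{-\mu}\dim V$. Taking $f\ne0$ gives $\theta\le2^{-\mu}\dim H$, as required.
\end{proof}

For a set $Z$ of rows, let $Z_{i,j}=\{x\in Z:x_i=j\}$. Given subspaces $L_x$ of a common space, let $L_Z=\sum_{x\in Z}L_x$. The second statement says that if splitting the rows along any one coordinate does not increase the total dimension much, then all but a few of the $L_x$ lie in one small space. The minimization in the proof is modeled on Petridis's proof of Pl\"unnecke's inequality~\cite{Pet12}.

\begin{lemma}[Row lemma]\label{lem:rows}
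Let $(L_x)_{x\in X}$ be subspaces of a space $H$, and let $\lambda>0$ satisfy
\[
\sum_{i\in[N]}\sum_{j\in[m]}\dim L_{X_{i,j}}\le\lambda\tau .
\]
Then there is a subspace $W\subseteq H$ with $\dim W\le\tau$ such that $L_x\subseteq W$ for all but at most $\lambda^N\dim H$ rows $x\in X$.
\end{lemma}

\begin{proof}
Choose a subspace $W\subseteq H$ that minimizes
\[
\Phi(W)=\lambda\dim W+\sum_{i,j}\dim\bigl((L_{X_{i,j}}+W)/W\bigr).
\]
Since $\lambda\dim W\le\Phi(W)\le\Phi(0)\le\lambda\tau$, we have $\dim W\le\tau$.

For $Z\subseteq X$ let $r(Z)=\dim((L_Z+W)/W)$ and $W'=W+L_Z$. The kernel of the surjection
\[
(L_{X_{i,j}}+W)/W\longrightarrow(L_{X_{i,j}}+W')/W'
\]
contains $(L_{Z_{i,j}}+W)/W$, which has dimension $r(Z_{i,j})$. Therefore
\[
0\le\Phi(W')-\Phi(W)\le\lambda\,r(Z)-\sum_{i,j}r(Z_{i,j}).
\]
In particular, $\sum_jr(Z_{i,j})\le\lambda\,r(Z)$ for every $Z\subseteq X$ and every $i$. Split $X$ along the first coordinate, split each part along the second coordinate, and so on. After $N$ rounds the nonempty parts are single rows, and we obtain
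\[
\sum_{x\in X}r(\{x\})\le\lambda^Nr(X)\le\lambda^N\dim H .
\]
Every row with $L_x\not\subseteq W$ contributes at least $1$ to the left-hand side.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compression}]
As long as some nonzero $f\in H$ has support of density less than $\theta$, delete this support from $Y$ and restrict $H$ and all $L_x$ to the remaining columns. The hypotheses of the lemma are preserved, and $\dim H$ decreases. There are thus at most $3\tau\le m^N$ rounds, and the deleted columns have density at most $m^{N}\theta\le m^{-N}$. Let $Y'$ be the final set of columns. If now $H=0$ we are done, so assume that $H\ne0$.

Let $x\in X_{i,j}$ and $f\in L_x$. Both $y_{i,j}f$ and $(1-y_{i,j})f$ belong to $H$, and they lie in $H^{i,j,1}$ and $H^{i,j,0}$, respectively. Hence $L_{X_{i,j}}\subseteq H^{i,j,0}+H^{i,j,1}$. Since $\log(\dim H/\theta)\le4N\log m$, Lemma~\ref{lem:columns} gives
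\[
\sum_{i,j}\dim L_{X_{i,j}}\le2N\cdot3\tau\cdot4N\log m=\lambda\tau,\qquad\text{where }\lambda=24N^2\log m .
\]
Let $W$ be given by Lemma~\ref{lem:rows}, and let $X'=\{x\in X:L_x\subseteq W\}$. The spaces $L_x$ with $x\in X'$ span a space of dimension at most $\tau$, and by \eqref{eq:params},
\[
|X\setminus X'|\le3\lambda^N\tau\le m^w\tau=m^{N-w}.\qedhere
\]
\end{proof}

\section{Lower Bounds for Approximate Graph Coloring}\label{sec:coloring}

We now apply Theorem~\ref{thm:lifting} with $\mathfrak F$ the class of all fields. For a graph $\Gamma$, let $\thb(\Gamma)$ denote the Lov\'asz theta function of its complement. We use the following properties from~\cite{Lov79}: the value $\thb(\Gamma)$ is at most the chromatic number of $\Gamma$, it does not decrease when edges or isolated vertices are added, and it is at least $1+d/|\lambda_{\min}|$ if $\Gamma$ is $d$-regular with least adjacency eigenvalue $\lambda_{\min}$.

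\begin{theorem}\label{thm:coloring}
For every $\ell\ge3$ there is $\delta>0$ such that the following holds for all large $M$. A subspace circuit on $M$-vertex graphs that rejects every $3$-colorable graph and accepts every graph $\Gamma$ with $\thb(\Gamma)>\ell$ has size at least $2^{M^\delta}$.
\end{theorem}

We first recall what we need from~\cite{CGP26}. For a graph $G=(V,E)$, introduce variables $z_{v,c}$ for $v\in V$ and $c\in[3]$, and identify a coloring with its indicator vector. Fix a lexicographic monomial order. For $U\subseteq V$ and a rational polynomial $f$ in the variables of $U$, let $\red_U(f)$ be the reduction of $f$ modulo the vanishing ideal of the proper $3$-colorings of $G[U]$. The following integrality lemma is proved in~\cite{CGP26} using the lex game of Felszeghy, R\'ath, and R\'onyai~\cite{FRR06}.

\begin{lemma}[{\cite[Lemma~5.3]{CGP26}}]\label{lem:integrality}
Under a lexicographic order, the reduction of any monomial modulo the vanishing ideal of any subset of $\{0,1\}^k\subseteq\Q^k$ has integer coefficients.
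\end{lemma}

Given a map $\cl\colon2^V\to2^V$ with $U\subseteq\cl(U)$ for all $U$, let $R$ be the linear operator that sends a monomial $h$ mentioning exactly the vertices $U$ to $\red_{\cl(U)}(h)$. The satisfiability and reducibility conditions verified in the proof of~\cite[Theorem~6.1]{CGP26}, which rest on~\cite{CdRNPR23}, combine with~\cite[Lemma~4.2 and Claim~A.3]{CGP26} to give the following statement.

\begin{theorem}[\cite{CGP26,CdRNPR23}]\label{thm:operator}
For every sufficiently large constant $d$ there is $\varepsilon\in(0,1)$ such that, with probability $1-o(1)$, a random $d$-regular graph $G$ on $n$ vertices admits a lexicographic order and a map $\cl$ as above with the following properties, where $D=\lfloor\varepsilon n\rfloor$.
\begin{enumerate}
\item If $|U|\le D$, then $G[\cl(U)]$ is $3$-colorable, and $R(f)=\red_{\cl(U)}(f)$ for every polynomial $f$ in the variables of $U$.
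\item $R(zh)=R(zR(h))$ for every variable $z$ and every monomial $h$ of degree less than $D$.
\end{enumerate}
\end{theorem}

Fix such a graph, and let $N=3n$ and $w=\lfloor D/4\rfloor$. For a partial assignment $\sigma$ to the variables $z_{v,c}$, let $U_\sigma$ be the set of vertices that it mentions. Let $\kappa$ consist of the partial assignments $\sigma$ of size at most $w$ that agree with some proper $3$-coloring of $G[\cl(U_\sigma)]$. The next lemma uses the evaluation argument of~\cite[Lemma~4.4]{CGP26}.

\begin{lemma}\label{lem:universal}
The family $\kappa$ is realizable over every field.
\end{lemma}

\begin{proof}
The empty assignment is in $\kappa$ because $G[\cl(\varnothing)]$ is $3$-colorable. By Lemma~\ref{lem:integrality}, the operator $R$ maps every monomial to an integer polynomial. Reading the coefficients in a field $\F$ gives an $\F$-linear operator $R_\F$, which still satisfies the second item of Theorem~\ref{thm:operator}. Let
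\[
K_\F=\{f\in\Poly_{4w}:R_\F(f)=0\}.
\]
If $f\in K_\F$ has degree less than $4w$, then $R_\F(zf)=R_\F(zR_\F(f))=0$ for every variable $z$. A monomial and its multilinearization mention the same vertices and agree on Boolean points, so they have the same image under $R$. Hence $K_\F$ is a degree-$4w$ pseudo-ideal.

Let $\sigma$ have size at most $w$. By the first item of Theorem~\ref{thm:operator}, $R(\one_\sigma)=\red_{\cl(U_\sigma)}(\one_\sigma)$. If $\sigma\notin\kappa$, then $\one_\sigma$ vanishes on all proper colorings of $G[\cl(U_\sigma)]$. Thus $R(\one_\sigma)=0$ and $\one_\sigma\in K_\F$. If $\sigma\in\kappa$, then $\one_\sigma$ takes the value $1$ on some such coloring, and so does $R(\one_\sigma)$. An integer polynomial that takes the value $1$ at an integer point is nonzero over every field. Thus $\one_\sigma\notin K_\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
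Choose an even constant $d\ge9\ell^2$ for which Theorem~\ref{thm:operator} applies. By Friedman's theorem~\cite{Fri08}, a random $d$-regular graph has $|\lambda_{\min}|\le3\sqrt d$ with probability $1-o(1)$. For every large $n$ we can therefore fix $G=(V,E)$ as in Theorem~\ref{thm:operator} with $\thb(G)\ge1+\sqrt d/3>\ell$. Let $N$, $w$ and $\kappa$ be as above. Since $w=\Omega(N)$, there is a constant $C$ such that \eqref{eq:params} holds with $m=N^C$ for all large $n$.

We define $\alpha$ and $\beta$ as graphs on the vertex set $V\times[m]^3$. A row $x$ specifies a triple $x_v\in[m]^3$ for each $v\in V$, one pointer for each of the variables $z_{v,1},z_{v,2},z_{v,3}$. Let $\alpha(x)$ have the edges $\{(u,x_u),(v,x_v)\}$ for $uv\in E$. This graph is a copy of $G$ with isolated vertices, so $\thb(\alpha(x))>\ell$.

Given a column $y$, color the vertex $(v,j_1,j_2,j_3)$ with the least $c\in[3]$ such that $y_{(v,c),j_c}=1$, or with $3$ if there is no such $c$. Let $\beta(y)$ join all pairs of differently colored vertices. This graph is $3$-colorable.

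We check that the rectangle of every input variable $e$ is certified. Suppose that $e$ is an edge of $\alpha(x)$, say $e=\{(u,x_u),(v,x_v)\}$ with $uv\in E$. Let $I$ consist of the six variables of $u$ and $v$, and note that $w\ge6$ for large $n$. If $y_{x_I}\in\kappa$, then $y_{x_I}$ encodes a proper coloring of the edge $uv$. In that case the endpoints of $e$ receive different colors, and $e$ is an edge of $\beta(y)$. So $I$ is a certificate for $x$ against $\{y:\beta(y)_e=0\}$.

By Theorem~\ref{thm:lifting} and Lemma~\ref{lem:universal}, every circuit as in the statement on $nm^3=n^{O(1)}$ vertices has size greater than $\frac12m^{w/2}\ge2^n$, once $n$ is large. For general $M$, take the largest $n$ with $nm^3\le M$ and pad all the graphs with isolated vertices. Then $n\ge M^\delta$ for a constant $\delta>0$.
\end{proof}

\begin{corollary}\label{cor:explicit}
There is $\delta>0$ such that, for all large $M$, each of the following functions requires subspace circuits of size at least $2^{M^\delta}$:
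\begin{enumerate}
\item non-$3$-colorability of $M$-vertex graphs;
\item containment of an $M$-clique in graphs with $3M$ vertices;
\item a monotone function of $M$-vertex graphs that is computable in polynomial time.
\end{enumerate}
Their monotone polynomial programs have size $2^{\Omega(M^\delta)}$ over every field.
\end{corollary}

\begin{proof}
The first item is Theorem~\ref{thm:coloring} with $\ell=3$.

The dual of non-$3$-colorability accepts a graph $\xi$ if and only if the complement of $\xi$ is $3$-colorable. On the vertex set $[M]\times[3]$, join $(u,c)$ and $(v,c')$ for $u\ne v$ if $c\ne c'$ or $\xi_{uv}=1$. This graph has an $M$-clique exactly when the dual accepts, and each of its edges is a constant or a variable of $\xi$. The second item follows from the first by Proposition~\ref{prop:simulation}.

For the third item we use the construction of Tardos~\cite{Tar88}. Let $t(\Gamma)$ be an approximation of $\thb(\Gamma)$ within $1/(2M^2)$, computed by a fixed polynomial-time algorithm~\cite{GLS81}. Accept $\Gamma$ if $t(\Gamma)+|E(\Gamma)|/M^2\ge4$. Adding an edge lowers $t$ by at most $1/M^2$, so this function is monotone. It rejects $3$-colorable graphs and accepts graphs with $\thb>5$, so Theorem~\ref{thm:coloring} applies with $\ell=5$.

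The last sentence follows from Proposition~\ref{prop:simulation}.
\end{proof}

\section{Hardness over a Single Field}\label{sec:single}

When a circuit uses only one field, any linear degree lower bound can be lifted. Let $\mathcal C$ be an unsatisfiable set of constraints on $z_1,\dots,z_N$. Its polynomial encoding has an axiom $\one_\sigma$ for each constraint and each assignment $\sigma$ to the variables of that constraint which violates it.

The monotone function $\mathrm{Unsat}_{\mathcal C,m}$ has an input variable for each pair $(C,a)$, where $C\in\mathcal C$ and $a$ is a partial row whose domain is the set of variables of $C$. This variable switches on the constraint ``$y_a$ satisfies $C$''. The function accepts if no column $y$ satisfies all constraints that are switched on.

\begin{theorem}\label{thm:single}
Assume \eqref{eq:params}. Suppose that the constraints in $\mathcal C$ have arity at most $w$ and that $\mathcal C$ has no polynomial calculus refutation of degree at most $4w$ over $\F$. Then every subspace circuit over $\F$ for $\mathrm{Unsat}_{\mathcal C,m}$ has size greater than $\frac12m^{w/2}$.
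\end{theorem}

\begin{proof}
Let $K_\F$ be the smallest degree-$4w$ pseudo-ideal containing the axioms, and let $\kappa$ be the set of partial assignments $\sigma$ of size at most $w$ with $\one_\sigma\notin K_\F$. Since $1\notin K_\F$, the family $\kappa$ contains the empty assignment and is realizable over $\F$.

Let $\alpha(x)$ switch on the pairs $(C,a)$ such that $x$ extends $a$, and let $\beta(y)$ switch on those such that $y_a$ satisfies $C$. The function accepts $\alpha(x)$ because $\mathcal C$ is unsatisfiable, and it rejects $\beta(y)$. If $(C,a)$ is on in $\alpha(x)$ and off in $\beta(y)$, then $y_a$ violates $C$, so $y_a\notin\kappa$. The variables of $C$ therefore form a certificate, and Theorem~\ref{thm:lifting} applies.
\end{proof}

\begin{remark}[Tightness]
For constraints of constant arity, suppose that $\mathcal C$ has a refutation of degree $D$. Running degree-$D$ polynomial calculus on the constraints that are switched on is a monotone polynomial program of size $(Nm)^{O(D)}$ that accepts all $\alpha(x)$ and rejects all $\beta(y)$. So for linear degree, the bound for separating these inputs is optimal up to the constant in the exponent.
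\end{remark}

\begin{corollary}\label{cor:xor}
Let $\F$ have characteristic different from two. There is an explicit family of monotone functions on $k$ variables that has polynomial-size monotone span programs over $\F_2$ but requires subspace circuits of size $2^{k^{\Omega(1)}}$ over $\F$.
\end{corollary}

\begin{proof}
Let $\mathcal C$ be an unsatisfiable Tseitin system of parity constraints on an explicit constant-degree expander with $N$ edges. It requires polynomial calculus degree $\Omega(N)$ over $\F$~\cite{BGIP01}, so Theorem~\ref{thm:single} applies with $w=\Omega(N)$ and $m=N^{O(1)}$. The function $\mathrm{Unsat}_{\mathcal C,m}$ has $N^{O(1)}$ variables. It asks whether the equation $0=1$ lies in the $\F_2$-span of the parity equations that are switched on, and this is a span program.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that the rank method can be carried through circuits, provided that the underlying dual polynomials come from a polynomial calculus lower bound. With integral pseudo-reduction operators, the resulting bounds hold even if the circuit mixes fields.

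The most immediate open problem is to lift sublinear degree with a gadget of polynomial size. The obstacle in our proof is the factor $\lambda^N$ in Lemma~\ref{lem:rows}, which has to be absorbed by $m^w$. Removing it might also lead to a better exponent in Theorem~\ref{thm:coloring}.

The algorithm studied in~\cite{CGP26} solves linear systems over $\Z$, and such gates are not part of our model. Does Theorem~\ref{thm:coloring} remain true when they are added and charged for the bit length of their coefficients? One can ask the same for the monotone linear programming gates of~\cite{OP19}.

Finally, our hard function in $\mathsf P$ is computed by semidefinite programming. We do not know whether a simpler function, such as bipartite perfect matching, also requires large subspace circuits.

\appendix

\section{Proof of Proposition~\ref{prop:simulation}}\label{app:simulation}

For the first item, AND and OR are intersection and sum of bits over a common field, and transfer gates bring the arguments of any gate into its field. A span program is a polynomial program in which $\mathcal M$ has degree one, after a change of basis that makes the target equal to $1$, and with the remaining basis vectors as auxiliary variables. The only product of a variable with a nonzero polynomial that stays in degree one is a multiple of a constant, so multiplication is of no help before the target has been derived. It therefore suffices to simulate a polynomial program of size $S$ by a subspace circuit of size $O(S^3)$.

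Identify $\spn\mathcal M$ with $\F^{|\mathcal M|}$. For each listed polynomial $f$, take the image of its label under the map $1\mapsto f$, and let $V_0$ be the sum of these gates. For each auxiliary variable $u$, let
\[
W_u=\{f\in\spn\mathcal M:uf\in\spn\mathcal M\},
\]
and let $\phi_u$ be a linear map on $\spn\mathcal M$ that agrees on $W_u$ with multiplication by $u$. Define
\[
V_{t+1}=V_t+\sum_u\phi_u(V_t\cap W_u).
\]
On every input this chain of subspaces is increasing, so it is stable after $|\mathcal M|$ steps, at which point it equals the space of derivable polynomials. The output is the preimage of $V_{|\mathcal M|}$ under the map $\F\to\spn\mathcal M$ that sends $1$ to the polynomial $1$. The circuit has $O(S^2)$ gates, each of dimension at most $S$.

For the second item, replace every gate $g$ by a gate $g^*$ with $g^*(\xi)=g(\neg\xi)^\perp$, where $\perp$ now refers to the standard bilinear form on $\F_g^{s_g}$. Inputs, constants and transfers remain of the same type, and sums and intersections are exchanged. Images and preimages are exchanged as well, since $\phi(U)^\perp=(\phi^{\mathsf T})^{-1}(U^\perp)$ and $\phi^{-1}(U)^\perp=\phi^{\mathsf T}(U^\perp)$. The new circuit has the same size and computes $\neg f(\neg\xi)$.\qed

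\end{document}
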